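\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\pb}{\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\st}{{\rm st}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
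\title{Symplectic hypersurfaces and Gromov--Witten classes of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that every Gromov--Witten class of a closed symplectic manifold $X$, in any genus and any dimension, is a rational multiple of the class of a pseudocycle of smooth holomorphic curves. The curves lie in $X\times S^2$ and carry marked points on a Donaldson hypersurface, and the only perturbation is a domain-dependent almost complex structure. The factor $S^2$ serves to push ghost components of positive genus into high codimension.
\end{abstract}
\tableofcontents

\section{Introduction}\label{sec:intro}

Cieliebak and Mohnke~\cite{CM} achieved transversality for holomorphic spheres by marking their intersections with a Donaldson hypersurface~\cite{Do} and letting the almost complex structure depend on the marked domain. This defines the genus zero Gromov--Witten invariants of an integral symplectic manifold as counts of smooth curves. We show here that such hypersurfaces and perturbations compute the Gromov--Witten classes of every closed symplectic manifold $X$ in every genus, once $X$ is replaced by $X\times S^2$.

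In genus zero, Krestiachine~\cite{Kr} removed the integrality assumption, and Qin~\cite{Qi} identified the pseudocycle of~\cite{CM} with the virtual class of Fukaya, Oh, Ohta and Ono. Extensions to positive genus, using inhomogeneous terms in the style of Ruan and Tian~\cite{RT}, were proposed by Gerstenberger~\cite{Ge} and by Ionel and Parker~\cite{IP1}. These count curves relative to the hypersurface. Tehrani and Zinger~\cite{TZ} showed that, for $\dim X=2n$, the relative and absolute invariants agree if $(g,A)\neq(1,0)$ and $(n-5)g(g-1)\geq0$, and they gave counterexamples outside this range. Accordingly, the main theorem of~\cite{IP1} assumes that $A\neq0$ and that either $g\leq1$ or $\dim X\geq12$, and the other cases are left open there. Our results have no restriction on $g$, $A$, $\dim X$ or $[\om]$, and they identify the count with the virtual class of Hirschi and Swaminathan~\cite{HS}.
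\medskip

To formulate them, let $(W,\om)$ be a closed symplectic manifold of dimension $2n$. Fix $g,N\geq0$ with $g=0$ or $2g-2+N>0$, where $\bar\MM_{0,N}$ means a point for $N<3$. For $A\in H_2(W;\mathbb Z)$ let
$$
 \GW^W_{g,N,A}\in H_{2d}(\bar\MM_{g,N}\times W^N;\Q),\qquad d:=(n-3)(1-g)+N+c_1(A),
$$
be the Gromov--Witten class of~\cite{HS}. Fundamental classes of orbifolds are always weighted by the inverse order of the generic isotropy group.

A {\em stabilizing pair of genus $g$} consists of an $\om$-tame almost complex structure $J$ and a closed $J$-complex hypersurface $Y\subset W$ such that
\begin{itemize}
\item[(a)] every closed $J$-holomorphic curve of genus at most $g$ in $Y$ is constant;
\item[(b)] every nonconstant $J$-holomorphic sphere maps at least three points to $Y$.
\end{itemize}
Such pairs always exist (Proposition~\ref{prop:pair}). For a subcurve $\Lambda$ of a nodal curve, let $e(\Lambda)$ be the number of nodes joining $\Lambda$ to the other components. Call $(C,x_1,\dots,x_N;p_1,\dots,p_N)\in\bar\MM_{g,N}\times W^N$ {\em spread} if the pointed curve has no automorphisms and
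$$
 e(\Lambda)+\#\{p_i\mid x_i\in\Lambda\}\geq ng+2
$$
for every connected subcurve $\Lambda\subset C$ of positive genus. Here $\#$ counts distinct points of $W$. The spread configurations form an open subset $\Om$, which is a manifold. For $g=0$ it is all of $\bar\MM_{0,N}\times W^N$.

Set $\ell:=Y\cdot A$, and fix an open set $\Om_0$ with compact closure in $\Om$. In Section~\ref{sec:coh} we define a Banach space $\KK$ of almost complex structures $K$, with origin $J$, which depend on a point of a stable curve with $N+\ell$ marked points. Let $\MM(K)$ be the moduli space of $K$-holomorphic maps
$$
 f:(C,x_1,\dots,x_N,z_1,\dots,z_\ell)\to W
$$
of class $A$, where $C$ is {\em smooth} of genus $g$, such that $f(z_i)\in Y$ for all $i$ and
$$
 \ev(f):=\bigl(\st(C,x_1,\dots,x_N),f(x_1),\dots,f(x_N)\bigr)\in\Om_0.
$$
By a $2d$-dimensional {\em pseudocycle} in a manifold we mean a smooth map from an oriented $2d$-manifold whose limit set is covered by countably many smooth images of manifolds of dimension at most $2d-2$. It defines a class in Borel--Moore homology. In a closed manifold this class is integral~\cite{Zi}.

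\begin{thm}\label{thm:pseudo}
Let $(J,Y)$ be a stabilizing pair of genus $g$ and let $\ell\geq3$. For all $K$ in a Baire subset of a neighbourhood of $J$ in $\KK$, the space $\MM(K)$ is an oriented manifold of dimension $2d$ and $\ev:\MM(K)\to\Om_0$ is a pseudocycle.
\end{thm}

\begin{thm}\label{thm:compare}
If this neighbourhood is small enough, the class of the pseudocycle is the restriction of $\ell!\,\GW^W_{g,N,A}$ to $\Om_0$.
\end{thm}

In particular, the class divided by $\ell!$ is independent of $(J,Y,K)$. For $g=0$ one takes $\Om_0=\Om$ and obtains the whole Gromov--Witten class. In positive genus the restriction to $\Om_0$ loses information. The main result says that nothing is lost after multiplying by a sphere.

\begin{thm}\label{thm:main}
Let $X$ be any closed symplectic manifold, let $2g-2+k>0$, and let $(J,Y)$ be a stabilizing pair of genus $g$ on $W=X\times S^2$. There exist integers $m,a,\delta>0$ and a closed oriented manifold $\Gamma$ of dimension $6g-6+2k$, depending only on $g$, $k$ and $\dim X$, with the following property.

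Let $A\in H_2(X;\mathbb Z)$ satisfy $\ell:=Y\cdot(A+a[S^2])\geq3$. For generic $K$ near $J$, generic $q_1,\dots,q_m\in S^2$ and a suitable smooth map $\phi:\Gamma\to\bar\MM_{g,k+m}$, let $\MM_\Gamma$ be the space of pairs $(\gamma,f)$, where $\gamma\in\Gamma$ and
$$
 f:(C,x_1,\dots,x_k,w_1,\dots,w_m,z_1,\dots,z_\ell)\to X\times S^2
$$
is a $K$-holomorphic map of class $A+a[S^2]$ from a smooth curve, subject to
$$
 (C,x,w)=\phi(\gamma),\qquad f(w_j)\in X\times\{q_j\},\qquad f(z_i)\in Y.
$$
Then $\gamma$ and the $X$-components of $f(x_1),\dots,f(x_k)$ define a pseudocycle $\MM_\Gamma\to\Gamma\times X^k$. The image of its class in $H_*(\bar\MM_{g,k}\times X^k;\Q)$ is
$$
 2^g\,\delta\;\ell!\;\GW^X_{g,k,A}.
$$
\end{thm}

For the pairs of Proposition~\ref{prop:pair}, the classes $A$ with $\ell<3$ have $\GW^X_{g,k,A}=0$. Thus one hypersurface serves for all $k$ and $A$. This has an arithmetic consequence.

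\begin{cor}\label{cor:denominators}
Let $[\om]$ be integral and $2g-2+k>0$. There are positive integers $c,D,a$, independent of $A$, such that
$c\,\bigl(D(\om(A)+a)\bigr)!\;\GW^X_{g,k,A}$
comes from integral homology for every $A$ with $\om(A)\geq0$.
\end{cor}

\begin{remark}
In positive genus, smooth $K$-holomorphic curves in $X$ itself cannot give the Gromov--Witten classes. Take $X=S^2$, $g=1$ and $A=[S^2]$. Constant maps are $K$-holomorphic for every domain-dependent $K$. By positivity of intersections of graphs, a $K$-holomorphic map $T^2\to S^2$ of degree one would take each value exactly once, which is impossible. Yet the Gromov--Witten class with two point insertions equals $2$, by formula~\eqref{eq:tev} below. So the restriction to $\Om$ in Theorem~\ref{thm:compare} and the extra factor in Theorem~\ref{thm:main} cannot simply be dropped. Discarding ghosts leads instead to reduced invariants, which Xu~\cite{Xu} has defined in all genera by virtual methods.
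\end{remark}

\begin{remark}
Several ingredients are borrowed. Coherent perturbations and the treatment of tangencies are adapted from~\cite{CM}. Fundamental classes of spaces with boundary of codimension two are used as in~\cite{IP1,IP2}. Thickening by terms that vanish along $Y$, and then forgetting the points $z_i$, is the strategy of~\cite{Qi} in genus zero. Comparing two charts through a common thickening goes back to~\cite{AMS,HS}. The number $2^g$ is the virtual Tevelev degree of $\PP^1$, see~\cite{BP}. The new steps are the spread condition, its realization in $X\times S^2$, and a comparison argument that tolerates ghosts of positive genus inside $Y$.
\end{remark}

\section{Nodal curves}\label{sec:curves}

Curves are connected and nodal, and genus means arithmetic genus. A {\em subcurve} is a union of irreducible components. Nodes and marked points are called {\em special}. A {\em ghost} of a map is a maximal connected subcurve on which it is constant. Stabilization contracts subcurves of genus zero and has connected fibres.

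\begin{lemma}\label{lem:spread}
(a) The set $\Om$ is open.

(b) Let $f:C\to W$ be a continuous map from a pointed curve with $\ev(f)\in\Om$. If $f$ is constant on a connected subcurve $\Lambda$ of positive genus, then $e(\Lambda)\geq ng+1$.
\end{lemma}

\begin{proof}
(a) Having no automorphisms is an open condition. Consider a convergent sequence of configurations with subcurves $\Lambda_\nu$ that violate the defining inequality. A subsequence of the $\Lambda_\nu$ converges to a connected subcurve with the same genus, the same marked points and the same value of $e$. The number of distinct points $p_i$ can only drop in the limit. So the limit violates the inequality too.

(b) The image $\Lambda':=\st(\Lambda)$ is a connected subcurve of positive genus. Let $y$ be a node joining $\Lambda'$ to another component, or a marked point $x_i\in\Lambda'$ with $f(x_i)\neq f(\Lambda)$. The connected set $\st^{-1}(y)$ meets both $\Lambda$ and a component outside $\Lambda$. It therefore contains one of the nodes counted by $e(\Lambda)$. There are at least $ng+1$ such points $y$, and their fibres are disjoint.
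\end{proof}

For $I\subset\{1,\dots,\ell\}$ let $\NN_I$ be the moduli space of stable genus $g$ curves with marked points $x_1,\dots,x_N$ and $z_i$, $i\in I$, whose stabilization with respect to the $x_j$ has no automorphisms. For $g=0$ we require only that $N+|I|\geq3$. Forgetful maps are injective on automorphism groups, so $\NN_I$ is a manifold and carries a universal curve $\UU_I$. We omit the index when $I=\{1,\dots,\ell\}$, and we write $\pi_I:\UU\to\UU_I$ for the forgetful map.

\section{Coherent almost complex structures}\label{sec:coh}

Fix a stabilizing pair $(J,Y)$. A {\em perturbation} is a smooth section $\kappa$ over $\UU\times W$ of the bundle of $J$-antilinear endomorphisms of $TW$ which vanishes on $\UU\times Y$. It defines the domain-dependent almost complex structure $K:=Je^\kappa$. This structure equals $J$ along $Y$, and it is tame if $\kappa$ is small.

\begin{definition}
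A perturbation $\kappa$ is {\em coherent} if there are smooth sections $\kappa^I$ over $\UU_I\times W$ with the following property. Let $\Lambda$ be a subcurve of a fibre of $\UU$ all of whose connected components have positive genus, and let $I=\{i\mid z_i\notin\Lambda\}$. Then $\kappa=\pi_I^*\kappa^I$ on the components not belonging to $\Lambda$.
\end{definition}

In other words, outside $\Lambda$ the perturbation does not see the points $z_i\in\Lambda$. For $g=0$ the condition is empty.

\begin{lemma}\label{lem:coh}
There is a separable Banach space $\KK$ of coherent perturbations, on which $\kappa\mapsto\kappa^I$ is linear and continuous in the $C^\infty$-topology, with the following property. Every non-special point of a fibre $C$ of $\UU$ lies in a disk $O\subset C$ whose closure contains no special point, and such that each section with compact support in $O\times(W\setminus Y)$ is a uniform limit of restrictions to $C\times W$ of elements of $\KK$ that vanish over $C\setminus O$.
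\end{lemma}

\begin{proof}
Let $z$ be a non-special point on a component $F\subset C$. Let $P$ consist of the indices of the $z_i$ on $F$, together with the index of one $z_i$ from each genus zero tail that is attached to $F$ and carries no $x_j$. Then $\pi_P$ does not contract $F$, and it maps all $z_i$, $i\in P$, to smooth points of the image of $F$. The point $\pi_P(z)$ is non-special and differs from all $\pi_P(z_j)$.

Choose small coordinate neighbourhoods $O'\Subset O''$ of $\pi_P(z)$ in $\UU_P$, each meeting every fibre in a disk or not at all. We may assume that every point of $O''$ is non-special and lies on the same component as all $z_i$, $i\in P$. We may also assume that, for our curve $C$, no $\pi_P(z_j)$ lies in the closure of $O''$. Let $\chi:\UU_P\to[0,1]$ be smooth, equal to $0$ on $O'$ and to $1$ outside $O''$. For a section $\theta$ with compact support in $O'\times(W\setminus Y)$ put
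\begin{equation}\label{eq:elementary}
 \kappa:=\pi_P^*\theta\cdot\prod_{j\notin P}\chi\bigl(\pi_P(z_j)\bigr).
\end{equation}
On $C$ the product equals $1$. So these sections restrict to all compactly supported sections over the disk $O:=C\cap\pi_P^{-1}(O')$.

We claim that $\kappa$ is coherent. Set $\kappa^I:=0$ if $P\not\subset I$. Otherwise define $\kappa^I$ by~\eqref{eq:elementary}, omitting the factors with $j\notin I$. Let $\Lambda$ and $I$ be as in the definition, in any fibre, and let $y$ be a point on a component $F'$ outside $\Lambda$. Both $\kappa$ and $\pi_I^*\kappa^I$ vanish at $y$ unless
$$
 \pi_P(y)\in O'\quad\text{and}\quad\pi_P(z_j)\notin O'\ \text{ for all }j\in I\setminus P,
$$
so assume this.

Suppose that $\pi_P$ contracts $F'$. As $\pi_P(y)$ is non-special, $F'$ lies on a genus zero tail contracted to this point. The part of the tail formed by $F'$ and the components beyond it contains no component of $\Lambda$, because each connected component of $\Lambda$ has positive genus. By stability it carries some $z_j$. Then $j\in I\setminus P$ and $\pi_P(z_j)=\pi_P(y)\in O'$, a contradiction.

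Hence $F'$ is not contracted, and the subcurve $\pi_P(\Lambda)$ meets $\pi_P(F')$ only in nodes. It follows that no $z_i$ with $i\in P$ lies on $\Lambda$, and that $\pi_P(z_j)\notin O''$ for $z_j\in\Lambda$. So $P\subset I$ and the omitted factors equal $1$. This proves the claim.

Data $(P,O',O'',\chi)$ that work for $(C,z)$ work for all nearby pairs, so countably many data suffice. For each of them take a countable dense set of sections $\theta$. Let $\KK$ be the space of $\ell^1$-combinations of the resulting sections, with weights decreasing so fast that the sums defining $\kappa$ and all $\kappa^I$ converge in $C^\infty$.
\end{proof}

We identify $\kappa\in\KK$ with $K=Je^\kappa$. On an unstable domain, $K$ is pulled back from the stabilization.

\section{Symplectic hypersurfaces}\label{sec:hyp}

{\bf Existence.}
The following is the argument of~\cite[Section 8]{CM}, with the genus taken into account.

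\begin{prop}\label{prop:pair}
Every closed symplectic manifold $(W,\om)$ has stabilizing pairs of every genus $g$. If $[\om]$ is integral, $Y$ can be chosen Poincar\'e dual to $D[\om]$ for any large $D$.
\end{prop}

\begin{proof}
Let $\om_0$ be a positive multiple of a rational symplectic form close to $\om$, with $[\om_0]$ integral. Take $\om_0=\om$ if $[\om]$ is integral. There is an $\om_0$-compatible $J_0$ tamed by $\om$. Fix a $C^0$-ball around $J_0$ whose members are uniformly tamed by both forms. There is a constant $D_*$ such that
$$
 \om_0(B)\geq1\quad\text{and}\quad c_1(B)\leq D_*\,\om_0(B)
$$
for the class $B$ of any nonconstant curve that is holomorphic for a structure in this ball. By~\cite{Do} and~\cite[Section 8]{CM}, for large $D$ there is a hypersurface $Y$ dual to $D[\om_0]$ which is $J$-complex for some $J$ in the ball.

Perturb $J$, keeping $TY$ invariant, so that all simple curves in $Y$ are regular. Those of genus $h\leq g$ and class $B$ form a manifold of dimension
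$$
 2\bigl((n-4)(1-h)+c_1(B)-D\om_0(B)\bigr).
$$
Next perturb $J$ on $W\setminus Y$ so that simple spheres with prescribed contact orders to $Y$ are regular~\cite[Proposition 6.9]{CM}. Those meeting $Y$ in exactly $j\leq2$ points of the domain form manifolds of dimension
$$
 2\bigl(n-3+j+c_1(B)-D\om_0(B)\bigr).
$$
Both numbers are negative if $D>D_*+(n+4)(g+1)$. Passing to underlying simple curves gives (a) and (b).
\end{proof}

{\bf Intersection numbers.}
We consider solutions $f$ of class $A$ of equations $\pb_Kf+\nu=0$, where $K=J$ and $\nu=0$ along $Y$. The term $\nu$ is needed only in Section~\ref{sec:compare}. We apply~\cite[Proposition 7.1]{CM} to the graph of $f$. It shows that each component either lies in $Y$, or meets $Y$ in finitely many points whose local intersection numbers are the contact orders, and hence positive. A component in $Y$ is constant by (a).

Thus every connected component $\Lambda$ of $f^{-1}(Y)$ is a point or a ghost. Let $\iota(\Lambda)\geq1$ be the sum of the contact orders of the branches at $\Lambda$ that do not lie in $Y$. These numbers add up to $\ell$. Call $f$ {\em fully marked} if each $\Lambda$ contains exactly $\iota(\Lambda)$ of the points $z_1,\dots,z_\ell$.

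\begin{lemma}\label{lem:marked}
(a) A Gromov limit of fully marked solutions is fully marked.

(b) Every solution can be fully marked after inserting stable ghost spheres.

(c) If $f$ is fully marked, every point at which a component not contained in $Y$ meets $Y$ is special.

(d) On a smooth domain, $f$ is fully marked if and only if $f(z_i)\in Y$ for all $i$. In this case $f$ is transverse to $Y$.
\end{lemma}

\begin{proof}
(a) Choose small disjoint neighbourhoods of the sets $\Lambda$ of the limit map. Then $\iota(\Lambda)$ is the winding number around $Y$ along the boundary of the neighbourhood. The corresponding part of a nearby solution has the same intersection number, and it contains exactly those $z_i$ that converge to $\Lambda$.

(b) If $\Lambda$ is a ghost, put $\iota(\Lambda)$ points on it. If it is a non-special point with $\iota(\Lambda)=1$, mark it. Otherwise insert a sphere at $\Lambda$ and put $\iota(\Lambda)$ points on it.

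Parts (c) and (d) follow from $\iota(\Lambda)\geq1$ and $\sum\iota(\Lambda)=\ell$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $u_\nu$ be continuous maps from pointed curves which converge uniformly to a $J$-holomorphic stable map $f$. For large $\nu$, every unstable sphere in the domain of $u_\nu$ has positive $\om$-area and contains at least three points that are mapped to $Y$.
\end{lemma}

\begin{proof}
Along a subsequence, such spheres converge to a tree $\Lambda$ of spheres with at most two marked points and outer nodes in total. This tree contains an unstable component $F$, and $f$ is nonconstant on $F$. So the area is positive, and $F$ meets $Y$ in three points. Since $\Lambda$ is a tree, these points lie in different connected components of $(f|_\Lambda)^{-1}(Y)$. Each of these has positive intersection number, so the intersections persist under uniform approximation.
\end{proof}

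{\bf Compactness.}
Let $\bar\MM(K)$ be the space of fully marked $K$-holomorphic stable maps of genus $g$ and class $A$ with $\ev(f)\in\Om$.

\begin{prop}\label{prop:compact}
For $K$ near $J$, the part of $\bar\MM(K)$ over $\bar\Om_0$ is compact, and all its elements have stable domains.
\end{prop}

\begin{proof}
Compactness follows from Gromov's theorem and Lemma~\ref{lem:marked}(a). Suppose that $K_\nu\to J$, and that $f_\nu\in\bar\MM(K_\nu)$ lies over $\bar\Om_0$ and has an unstable component. This component is a nonconstant sphere, so it does not lie in $Y$. A subsequence of the $f_\nu$ converges to a $J$-holomorphic stable map. By Lemma~\ref{lem:three} and Lemma~\ref{lem:marked}(c), the component has three special points for large $\nu$. This is a contradiction.
\end{proof}

\section{Proof of transversality}\label{sec:trans}

We need a version of~\cite[Lemma 6.6]{CM} for arbitrary genus.

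\begin{lemma}\label{lem:jets}
Let $D$ be a real linear Cauchy--Riemann operator on a complex vector bundle $E$ over a closed connected Riemann surface. Let $p_1,\dots,p_r$ be distinct points. Let $\mathcal P$ be a space of smooth $E$-valued $(0,1)$-forms vanishing near the $p_i$, whose $C^0$-closure contains all smooth forms supported in some open disk $O$. Then ${\rm im}\,D+\mathcal P$ is the space of all $(0,1)$-forms. Moreover, given $j_i\geq0$ and $e_i\in E_{p_i}$, there is a smooth section $\xi$ with $D\xi\in\mathcal P$ and
$$
 \xi=e_i\zeta^{j_i}+o(|\zeta|^{j_i})
$$
in a given holomorphic coordinate $\zeta$ centred at $p_i$, for each $i$.
\end{lemma}

\begin{proof}
Write $D=\pb+B$ with $B$ antilinear, and let $s$ be the canonical section of $\OO(\sum j_ip_i)$. Then $D(s\xi')=sD'\xi'$, where $D'=\pb+(\bar s/s)B$ acts on $E\otimes\OO(-\sum j_ip_i)$. Its zero order term is bounded, so $D':W^{1,q}\to L^q$ is Fredholm for $q>2$.

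Consider the sum of $s^{-1}\mathcal P$ and the image under $D'$ of the sections vanishing at all $p_i$. It is closed. An element of its annihilator solves the adjoint equation away from the $p_i$ and vanishes on $O$, so it is zero by unique continuation. Hence the sum is all of $L^q$.

Taking all $j_i=0$ gives the first assertion. For the second, start from any smooth $\xi'$ with the required values at the $p_i$. Correct it by a section vanishing at the $p_i$ so that $D'\xi'\in s^{-1}\mathcal P$. Then $\xi=s\xi'$ is smooth by elliptic regularity, and it has the stated form because $\xi'$ is continuous.
\end{proof}

Let $f\in\bar\MM(K)$ have a stable domain. Forget the points $z_i$ that lie on ghosts of positive genus, and stabilize. We call the result the {\em reduction} of $f$. It has the same image under $\ev$ as $f$, and its domain lies in some $\NN_I$. By coherence, its nonconstant components solve the equation defined by $\kappa^I$. Its {\em type} consists of the dual graph, the classes of the components, the set $\mathcal G$ of genus zero ghosts lying in $Y$, and the contact orders at the nodes adjacent to these. There are countably many types.

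\begin{prop}\label{prop:trans}
For $K$ in a Baire subset of a neighbourhood of $J$ in $\KK$, the reductions of each type lie in a transversally cut out manifold, on which $\ev$ is smooth. This manifold has dimension $2d$ if the domain of $f$ is smooth, and dimension at most $2d-2$ otherwise.
\end{prop}

We call such $K$ {\em regular}.

\begin{proof}
Fix a type with $e$ nodes. Consider triples consisting of $K$, a curve in the corresponding stratum of $\NN_I$, and $K$-holomorphic maps on the normalizations of its nonconstant components. Each of these components contains a disk on which $df\neq0$ and $f\notin Y$. By Lemma~\ref{lem:coh}, variations of $K$ produce a dense set of $(0,1)$-forms on a smaller disk without affecting the other components. So Lemma~\ref{lem:jets} applies. It shows that the triples form a Banach manifold, and that leading terms at the special points can be prescribed independently. We impose three sets of conditions.
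\begin{enumerate}
\item The values match at each node between nonconstant components, and at the nodes adjacent to each ghost.
\item The points $z_i$ on nonconstant components, and the ghosts in $\mathcal G$, are mapped to $Y$.
\item At each node $p$ adjacent to a ghost in $\mathcal G$, the contact order is at least the prescribed number $m_p$.
\end{enumerate}
The first two are transverse, since evaluation at all special points is a submersion. For the third, let $h$ be the normal coordinate of $f$ in a chart adapted to $Y$, and write $\zeta=s+it$. By~\cite[Lemma 6.4]{CM}, applied to the graph, the condition reads $\partial_s^jh(p)=0$ for $1\leq j<m_p$. On the sections provided by Lemma~\ref{lem:jets}, the derivatives of these functions form a surjective triangular system. So all conditions together are transverse. The Sard--Smale theorem now yields the Baire set.

We count complex dimensions. Let $h\leq g$ be the total genus of the ghosts. The domain contributes $3g-3+N+|I|-e$. Each ghost $\Lambda$ imposes $n(e(\Lambda)-1)$ matching conditions. So by Riemann--Roch the maps subject to (1) contribute $n(1-g)+c_1(A)+nh$.

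Each $z_i$ on a nonconstant component imposes one condition. A ghost $\Lambda\in\mathcal G$ imposes $1+\sum(m_p-1)=\iota(\Lambda)-e(\Lambda)+1$ conditions, and it carries $\iota(\Lambda)$ of the $z_i$. Thus (2) and (3) amount to $|I|-\sum_{\Lambda\in\mathcal G}(e(\Lambda)-1)$ conditions. The dimension is therefore
$$
 d+nh-e'-|\mathcal G|,\qquad\text{where }e':=e-\sum_{\Lambda\in\mathcal G}e(\Lambda).
$$
Distinct ghosts are disjoint, so $e'\geq0$ counts the nodes that do not join a member of $\mathcal G$ to a nonconstant component.

If $h>0$, then $e'\geq ng+1$ by Lemma~\ref{lem:spread}(b), and the dimension is at most $d-1$. If $h=0$ and $e>0$, then $e'+|\mathcal G|\geq1$, with the same conclusion. If $e=0$, the dimension is $d$.
\end{proof}

\begin{remark}\label{rem:path}
The same proof applies to generic paths $K_t$, $0<t<1$, with given endpoints. All real dimensions then increase by one.
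\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Let $K$ be regular and near $J$. By Lemma~\ref{lem:marked}(d) and Proposition~\ref{prop:trans}, $\MM(K)$ is a manifold of dimension $2d$. It is oriented by the canonical orientation of the determinant line and the complex coorientation of $Y$. By Proposition~\ref{prop:compact}, its limit set lies in the closed subset
\begin{equation}\label{eq:L}
 L:=\Om_0\cap\ev\bigl(\bar\MM(K)\setminus\MM(K)\bigr)
\end{equation}
of $\Om_0$. By Proposition~\ref{prop:trans}, $L$ is covered by images of manifolds of dimension at most $2d-2$.
\end{proof}

\section{Comparison with the virtual class}\label{sec:compare}

{\bf Homology.}
For a locally compact, second countable Hausdorff space $S$, let $H_j(S)$ denote rational Borel--Moore homology. This is the dual of \v Cech cohomology with compact supports. Dimension means covering dimension. It is not raised by countable unions of compact sets, by smooth maps into Banach manifolds, or by quotients by compact Lie groups.

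If $R\subset S$ is closed and $\dim R\leq j-2$, then $H_j(S)\to H_j(S\setminus R)$ is an isomorphism. Now let $\pi:\hat S\to S$ be proper, and let $M\subset\hat S$ be an open subset which is an oriented $j$-manifold. If $R:=\pi(\hat S\setminus M)$ has dimension at most $j-2$, the pushforward of the fundamental class over $S\setminus R$ extends uniquely to a class $\pi_*[M]\in H_j(S)$. This is how a pseudocycle defines a class.

A continuous section $s$ of an oriented orbibundle of rank $r$ gives, by cap product with the Thom class, a map
$$
 s^!:H_j(S)\to H_{j-r}(s^{-1}(0)).
$$
It is compatible with restriction to open sets, proper pushforward and direct sums. It is invariant under homotopies of $s$ that fix the zero set.

{\bf The global chart.}
We recall what we need from the construction in~\cite{HS}. There are a compact group $G={\rm PU}(N'+1)$ and a complex $G$-manifold $\BB$ of unobstructed $N$-pointed stable maps $C_b\to\PP^{N'}$ without automorphisms. Its universal curve $\CC\to\BB$ is a versal family. The map to $\PP^{N'}$ is called a {\em framing} of $C_b$. The thickening $T$ consists of triples $(b,u,\eta)$ with $u:C_b\to W$ and
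$$
 \pb_Ju+\langle\eta\rangle=0.
$$
Here $\eta$ lies in a finite-dimensional space $E_{b,u}$ of holomorphic sections, and $\langle\eta\rangle$ is a $(0,1)$-form linear in $\eta$. The obstruction bundle is $E\oplus\FF$, where $\FF_b={\rm Lie}(G)\oplus H^1(C_b,\OO)$. It has a continuous equivariant section $(\eta,\rho)$. The following facts hold.
\begin{itemize}
\item[(T1)] The pair $(u,\eta)$ is a pseudoholomorphic map into the total space of a vector bundle, and it is regular at the zeros of $(\eta,\rho)$. The manifold structure on $T$ and the bundle structure on $E$ come from the gluing theorem below.
\item[(T2)] For a fixed $J$-holomorphic stable map, the framings modulo $G$ form a manifold of dimension ${\rm rank}\,\FF$. On it, $\rho$ has exactly one zero, of local degree $+1$. (The second component of $\rho$ is a coordinate on the Picard group. Where it vanishes, the framings form one orbit of $G^{\mathbb C}$, and the first component selects one $G$-orbit.)
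\item[(T3)] $\GW^W_{g,N,A}=\ev_*\,(\eta,\rho)^![T/G]$.
\end{itemize}
The gluing theorem is that of Swaminathan~\cite[Theorem 3.5]{Sw}. Take an analytic family of nodal curves over a complex manifold, and a Cauchy--Riemann equation with a smooth finite-dimensional family of inhomogeneous terms supported away from the nodes. Then the solutions with surjective linearization form an open subset of the solution space. This subset is a topological manifold, and its projection to the base is a topological submersion.

Let $\BB_\ell\to\BB$ be the proper map obtained by adding marked points $z_1,\dots,z_\ell$. Let $\hat\BB\subset\BB_\ell$ be the open set where the marked curve belongs to $\NN$. The group $G$ acts freely on $\hat\BB$. The map $\hat\BB/G\to\NN$ is a submersion whose fibres consist of framings modulo $G$.

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
We construct a homology between the global chart and $\MM(K)$, in five steps.

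{\bf Step 1: a neighbourhood of the zero set.}
Let $\XX$ be the space of pairs $(b,u)$ with $u:C_b\to W$ continuous. We give it the topology of uniform convergence, that is, Hausdorff convergence of graphs in $\CC\times W$. Let $\ZZ\subset\XX$ be the compact set of zeros of $(\eta,\rho)$ lying over $\bar\Om_0$. Choose an invariant open neighbourhood $\OO$ of $\ZZ$ so small that the following hold.
\begin{itemize}
\item The image of $\bar\OO$ in $\BB$ is relatively compact, $\ev(\bar\OO)\subset\Om$, and $G$ has finite stabilizers on $\bar\OO$. Every $J$-holomorphic $(b,u)\in\bar\OO$ gives a point $(b,u,0)\in T$.
\item For $(b,u)\in\bar\OO$, every unstable component of $C_b$ has positive area and three points mapped to $Y$ (Lemma~\ref{lem:three}).
\item The maps in $\bar\OO$ send uniformly small subsets of $C_b$ into balls too small to contain a nonconstant sphere that is holomorphic for a structure near $J$.
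\end{itemize}
By the last condition there is no bubbling in $\bar\OO$. So, for bounded parameters, the solutions in $\bar\OO$ of the equations below form compact sets. By the second condition and Lemma~\ref{lem:marked}(c), every full marking of such a solution has a stable domain.

Using Tietze's theorem and averaging, extend $\rho$ from the $J$-holomorphic elements to a continuous equivariant section of $\FF$ over $\bar\OO$. On $T$ this extension agrees with the original $\rho$ where $\eta=0$. So it may be used in (T3) over $\Om_0$.

{\bf Step 2: the choice of $K$.}
Let $K$ be regular. Join $K_0=J$ to $K_1=K$ by a smooth path $K_t$ which is generic as in Remark~\ref{rem:path}. We claim that the following hold if the path is close enough to $J$.
\begin{itemize}
\item[(K1)] No $(b,u)\in\partial\OO$ over $\bar\Om_0$ with $\rho(b,u)=0$ has a full marking that makes it $K_t$-holomorphic.
\item[(K2)] Let $f\in\MM(K)$. On the manifold of framings $b$ with $(b,f)\in\OO$, taken modulo $G$, the section $\rho$ has a compact zero set and degree one.
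\end{itemize}
If (K1) failed for a sequence of paths tending to $J$, a limit would lie in $\ZZ\cap\partial\OO$, which is empty.

For (K2), let $f_\nu\in\MM(K_\nu)$ with $K_\nu\to J$. We may assume that $f_\nu\to f\in\bar\MM(J)$, and the domain of $f$ lies in $\NN$. Let $\hat b\in\hat\BB/G$ be the unique framing of $f$ with $\rho=0$. A product chart for the submersion $\hat\BB/G\to\NN$ identifies a small closed ball of framings around $\hat b$ with balls of framings of the $f_\nu$. On these balls, $\rho(\cdot,f_\nu)$ converges uniformly to $\rho(\cdot,f)$. By compactness and the uniqueness in (T2), all zeros of $\rho(\cdot,f_\nu)$ in $\bar\OO$ lie in the interior of the ball for large $\nu$. So the degree is one by (T2). This proves the claim.

Consider the triples $(t,b,u)\in[0,1)\times\OO$ that have a full marking making them $K_t$-holomorphic. This set has some finite dimension $c_0$. Indeed, for $t=0$ it lies in $T$. For $t>0$ it is covered by the manifolds of Remark~\ref{rem:path} with framings added.

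{\bf Step 3: a generic thickening.}
The group $G$ need not act freely on $\BB$, so equivariant perturbations over $\BB$ need not achieve transversality. We therefore add a parameter. Let $V_0$ be a faithful complex representation of $G$, and let $V=V_0^{\oplus R}$. Let $\Sigma\subset V$ be the set of $R$-tuples that do not span $V_0$. Then $0\in\Sigma$, and $G$ acts freely on $V\setminus\Sigma$. Put $r:=\dim V+{\rm rank}\,\FF$. The codimension of $\Sigma$ tends to infinity with $R$, so we can arrange that
\begin{equation}\label{eq:Sigma}
 c_0+\dim\Sigma\leq2d+r-2.
\end{equation}

Fix an invariant open subset of $\CC$ which meets every component of every fibre and whose closure contains no node. Let $\nu$ be a smooth equivariant inhomogeneous term on $[0,1]\times V\times\CC\times W$, supported over this closure. We require that $\nu$ vanish along $Y$, for $v\in\Sigma$, and for $t=1$. Consider the equation
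\begin{equation}\label{eq:family}
 \pb_{K_t}u+\nu(t,v)^{0,1}=0,
\end{equation}
where the $(0,1)$-part is taken with respect to $K_t$.

Let $\hat\Ss$ be the space, modulo $G$, of tuples $(t,v,\hat b,u)$ of the following kind. The point $\hat b\in\hat\BB$ lies over some $b\in\BB$ with $(b,u)\in\OO$, and the pullback of $u$ to $C_{\hat b}$ is a fully marked solution of~\eqref{eq:family}. Let
$$
 \pi:\hat\Ss\to\Ss\subset\bigl([0,1]\times V\times\OO\bigr)/G
$$
be the map forgetting the $z_i$, and let $\Ss$ be its image. By Step 1 and Lemma~\ref{lem:marked}(a), both spaces are locally compact and $\pi$ is proper. Write $\Ss_t$ for the slice at time $t$.

Let $M\subset\hat\Ss$ be the open set where the domain is smooth and the equation, together with $u(z_i)\in Y$, is cut out transversally. For $t\in\{0,1\}$ we require this with $t$ held fixed. Then $M$ is an oriented manifold with boundary, of dimension $2d+r+1$. We claim that $\nu$ can be chosen so that
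\begin{equation}\label{eq:thin}
 \dim\pi(\hat\Ss\setminus M)\leq
 \begin{cases}2d+r-2&\text{over }t=0,\\ 2d+r-1&\text{over }0<t<1.\end{cases}
\end{equation}

Over $\Sigma$ we have $\nu=0$, and the bound follows from~\eqref{eq:Sigma}. Over $V\setminus\Sigma$ the action is free. There $\nu$ can be varied arbitrarily on a small disk in any component that does not lie in $Y$, independently on different components. We use rapidly convergent sums of sections compactly supported in the free locus, so that $\nu$ extends smoothly by zero.

Now repeat the proof of Proposition~\ref{prop:trans}, first for $t=0$ and then for $0<t<1$. The components not lying in $Y$ take the place of the nonconstant ones, and only ghosts in $Y$ are treated as ghosts. The term $\nu$ does not depend on the $z_i$, and $K_t$ is coherent, so the equation descends to the reduction. Since $\CC\to\BB$ is versal, the count is unchanged, except that the framing and $v$ add $r$ real dimensions and $t$ adds one. Finally, $\pi$ factors through the reduction. This proves~\eqref{eq:thin}.

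By~\eqref{eq:thin} we have a class $\pi_*[M]\in H_{2d+r+1}(\Ss\setminus(\Ss_0\cup\Ss_1))$. Write its image under the boundary map as $\sigma_1-\sigma_0$, with $\sigma_i\in H_{2d+r}(\Ss_i)$. Then $\sigma_0$ and $\sigma_1$ have the same image in $H_{2d+r}(\Ss)$. Away from $\pi(\hat\Ss\setminus M)$, the class $\sigma_i$ is the pushforward of the fundamental class of the corresponding boundary of $M$.

Consider the section $(v,\rho)$ over $\Ss$. At its zeros we have $\nu=0$. So by (K1), $\ev$ is proper on the part of its zero set lying over $\Om_0$. Restricting to $\Om_0$, we obtain
\begin{equation}\label{eq:cobordism}
 \ev_*(v,\rho)^!\sigma_0=\ev_*(v,\rho)^!\sigma_1\in H_{2d}(\Om_0).
\end{equation}

{\bf Step 4: the end $t=0$.}
Let $T^+$ be the space of $(v,b,u,\eta)$ with $(b,u)\in\OO$ and
$$
 \pb_Ju+\langle\eta\rangle+\nu(0,v)=0.
$$
This is the equation of (T1) over the base $V\times\BB$, with an inhomogeneous term added. (Lift $\nu$ horizontally to the total space of the vector bundle.) For $v=0$ the added term vanishes identically, so the linearization there is the one in (T1).

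Hence the gluing theorem applies as it does in~\cite{HS}. After restricting to small $v$ and $\eta$, the space $T^+$ is a topological manifold, $E$ is a vector bundle over it, and $v:T^+\to V$ is a topological submersion. The fibre over $0$ is an open subset of $T$. So $v^![T^+/G]=[T/G]$ there, and (T3) gives
\begin{equation}\label{eq:gw}
 \ev_*(\eta,v,\rho)^![T^+/G]=\GW^W_{g,N,A}\big|_{\Om_0}.
\end{equation}

For small $v$, the zero set of $\eta$ in $T^+/G$ is $\Ss_0$, by Lemma~\ref{lem:marked}(b). Let $\Ss_0^*\subset\Ss_0$ be the open set where $v\notin\Sigma$ and all full markings lie in $M$. Its complement has dimension at most $2d+r-2$, by~\eqref{eq:Sigma} and~\eqref{eq:thin}.

A point of $\Ss_0^*$ is a regular solution on a smooth curve. It is transverse to $Y$ and has no $u(x_j)$ on $Y$, since otherwise Lemma~\ref{lem:marked}(b) would give a nodal marking. So $\eta$ is transverse to zero along $\Ss_0^*$, and $\eta^![T^+/G]$ restricts to the fundamental class of $\Ss_0^*$. Over $\Ss_0^*$ the map $\pi$ is a covering of degree $\ell!$. It preserves orientations, because all intersections with $Y$ are positive. Therefore
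$$
 \sigma_0=\ell!\;\eta^![T^+/G].
$$
By~\eqref{eq:gw}, the left hand side of~\eqref{eq:cobordism} is the restriction of $\ell!\,\GW^W_{g,N,A}$.

{\bf Step 5: the end $t=1$.}
The set $L$ of~\eqref{eq:L} has dimension at most $2d-2$. So it suffices to compute the right hand side of~\eqref{eq:cobordism} over $\Om_0\setminus L$. There all $K$-holomorphic marked solutions are smooth and regular. Since $\nu=0$ at $t=1$, this part of $\hat\Ss$ lies in $\partial M$, and it is an open subset of
$$
 V\times\bigl(\hat\BB/G\times_\NN\MM(K)\bigr).
$$
Applying $v^!$ to its fundamental class removes the factor $V$. By (K2), applying $\rho^!$ and pushing forward to $\MM(K)$ then gives the fundamental class. So the right hand side of~\eqref{eq:cobordism} is the class of the pseudocycle. This proves Theorem~\ref{thm:compare}.
\end{proof}

\section{Products with a sphere}\label{sec:product}

In this section $\dim X=2n$ and $W=X\times S^2$. Put
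$$
 s:=(n+2)g+3,\qquad\mu:=3g-3+k.
$$
We denote the marked points in $\bar\MM_{g,k+m}$ by $x_1,\dots,x_k,w_1,\dots,w_m$. Let $U\subset\bar\MM_{g,k+m}$ be the open set of curves $C$ with the following property: every component of $\st(C,x)\in\bar\MM_{g,k}$ contains $s$ distinct smooth points that are images of points $w_j$.

\begin{lemma}\label{lem:U}
A configuration in $\bar\MM_{g,k+m}\times W^{k+m}$ is spread if its curve lies in $U$ and the $S^2$-components of its last $m$ points are distinct.
\end{lemma}

\begin{proof}
An automorphism of a curve in $U$ preserves each component of $\st(C,x)$ and fixes $s\geq2g+3$ points on it. So it acts trivially on $\st(C,x)$, and hence on $C$.

A connected subcurve $\Lambda\subset C$ of positive genus contains a component $F$ that is not contracted in $\st(C,x)$. Consider the fibres of the stabilization map over the $s$ given points in the image of $F$. Each of them meets $\Lambda$ and contains some $w_j$. So it contains either a point $w_j\in\Lambda$ or a node counted by $e(\Lambda)$. The $w_j$ have distinct values in $W$, and $s\geq(n+1)g+2$. This gives the required inequality.
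\end{proof}

The next lemma uses a Bertini argument of the kind found in~\cite{KV}.

\begin{lemma}\label{lem:Gamma}
For some $m$ with $m+g$ odd, there are a smooth projective variety $\Gamma$ of complex dimension $\mu$ and a morphism $\phi_0:\Gamma\to U$ whose composition with the projection to $\bar\MM_{g,k}$ has degree $\delta>0$.
\end{lemma}

\begin{proof}
There is a family $\CC\to B$ of stable $k$-pointed curves over an irreducible normal projective variety whose moduli map is finite and surjective~\cite[Chapter XII]{ACG}. Take the $(\mu+1)$-st power of a very ample line bundle on $\CC$. Containing a given component of a fibre imposes more than $\mu$ conditions on a section. So a general member of the linear system contains no component of any fibre.

Let $H$ be the sum of $(\mu+1)(s+\mu)$ general members. It is finite and flat over $B$, and it meets the generic fibre in $m$ distinct non-special points. No point of $\CC$ lies on more than $\mu+1$ of the members, and each member meets each component of each fibre. So every such component contains $s+\mu$ distinct points of $H$. At most $\mu$ of them are nodes.

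Let $B'$ be the normalization of $B$ in a splitting field of the generic fibre of $H$. The $m$ points extend to sections $w_1,\dots,w_m$ over $B'$, since $H$ is finite and $B'$ is normal. By flatness, their images cover $H$ in every fibre. They define a rational section of the projective morphism
$$
 B'\times_{\bar\MM_{g,k}}\bar\MM_{g,k+m}\to B'.
$$
Let $\Gamma$ be a resolution of the closure of this section. By continuity, the stabilization maps the $j$-th new marked point to $w_j$ over all of $\Gamma$. So $\Gamma$ maps into $U$, and it is generically finite over $\bar\MM_{g,k}$.

If $m+g$ is even, add one more marked point, placed together with $w_1$ on a new sphere.
\end{proof}

Set $a:=(m+g-1)/2$. Let $I^X_{g,k,A}:H^*(X^k;\Q)\to H^*(\bar\MM_{g,k};\Q)$ be the map corresponding to $\GW^X_{g,k,A}$ under Poincar\'e duality. We use three known properties of these maps.
\begin{itemize}
\item The product formula~\cite{HS}: for $2g-2+N>0$ and $(g,N)\neq(1,1),(2,0)$,
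$$
 I^{X\times S^2}_{g,N,A+a[S^2]}(\alpha\times\beta)=I^X_{g,N,A}(\alpha)\cup I^{S^2}_{g,N,a}(\beta).
$$
\item The fundamental class axiom~\cite{Hi}: inserting $1$ at an additional marked point pulls $I$ back under the forgetful map.
\item The genus reduction axiom~\cite{Hi}: the pullback of $I_{g,N,A}$ to $\bar\MM_{g-1,N+2}$ is $I_{g-1,N+2,A}$ with the diagonal class inserted.
\end{itemize}
The class $I^{S^2}_{g,k+m,a}(1^k,\pt^m)$ has degree zero. Apply genus reduction $g$ times, with the diagonal class $1\times\pt+\pt\times1$. This produces $2^g$ genus zero terms, each with $m+g=2a+1$ point insertions. Each term equals $1$, since a rational function of degree $a$ is determined by $2a+1$ general values. Thus
\begin{equation}\label{eq:tev}
 I^{S^2}_{g,k+m,a}(1^k,\pt^m)=2^g.
\end{equation}
Let $p:\bar\MM_{g,k+m}\to\bar\MM_{g,k}$ be the projection. For $\alpha\in H^*(X^k;\Q)$ we conclude that
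\begin{equation}\label{eq:product}
 I^W_{g,k+m,A+a[S^2]}\bigl(\alpha\times1,(1\times\pt)^m\bigr)=2^g\,p^*I^X_{g,k,A}(\alpha).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix distinct points $q^0_1,\dots,q^0_m\in S^2$. Let $Q$ be an open neighbourhood of $\phi_0(\Gamma)\times\{q^0\}$ that has compact closure in the product of $U$ with the space of distinct $m$-tuples in $S^2$. Let $\Om_0$ be the preimage of $Q$ in $\bar\MM_{g,k+m}\times W^{k+m}$. By Lemma~\ref{lem:U}, it has compact closure in $\Om$.

Choose $K$ as in Theorems~\ref{thm:pseudo} and~\ref{thm:compare}, for the class $A+a[S^2]$. The projection $\Om_0\to Q\times X^k$ is proper. So we obtain a pseudocycle $\MM(K)\to Q\times X^k$ whose class is $\ell!$ times the image of $\GW^W_{g,k+m,A+a[S^2]}$.

Embed $\phi_0$ in a finite-dimensional family of smooth maps $\Gamma\to U$ whose total map is a submersion. By Sard's theorem there is a member $\phi$ near $\phi_0$, and a tuple $q$ near $q^0$, such that $(\phi,q):\Gamma\to Q$ is transverse to $\MM(K)$ and to all the manifolds of Proposition~\ref{prop:trans}.

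The fibre product of $\Gamma$ with $\MM(K)$ is $\MM_\Gamma$. It is an oriented manifold of dimension
$$
 2\bigl((n-2)(1-g)+k+m+c_1(A)+2a\bigr)-4m=2\bigl((n-3)(1-g)+k+c_1(A)\bigr).
$$
Its limit set in $\Gamma\times X^k$ is covered by the fibre products with the other manifolds, and these have dimension at least two less. So $\MM_\Gamma$ is a pseudocycle.

Its class is the Gysin pullback of the class of $\MM(K)$ under $(\phi,q)\times{\rm id}$. Indeed, both classes are determined by their restrictions to the complement of these lower-dimensional sets, and there this is a transverse intersection of proper maps. Since $\phi$ is homotopic to $\phi_0$, formula~\eqref{eq:product} gives
$$
 \int_{\MM_\Gamma}(p\circ\phi)^*\beta\times\alpha
 =2^g\,\ell!\int_\Gamma(p\circ\phi_0)^*\bigl(\beta\cup I^X_{g,k,A}(\alpha)\bigr)
 =2^g\,\delta\,\ell!\;\bigl\langle\beta\times\alpha,\GW^X_{g,k,A}\bigr\rangle
$$
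for all $\beta\in H^*(\bar\MM_{g,k};\Q)$ and $\alpha\in H^*(X^k;\Q)$. This proves Theorem~\ref{thm:main}.
\end{proof}

For a pair from Proposition~\ref{prop:pair} with $D\geq3$, the inequality $\ell<3$ means that the nonzero class $A+a[S^2]$ has nonpositive $\om_0$-area. It then contains no $J$-holomorphic curve. So $\GW^X_{g,k,A}=0$ by~\eqref{eq:product} and the injectivity of $p^*$, as stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:denominators}]
Give $S^2$ area one. By Proposition~\ref{prop:pair}, we may take $Y$ dual to $D$ times the product symplectic class, with $D\geq3$ independent of $A$. Then $\ell=D(\om(A)+a)$. The pseudocycle $\MM_\Gamma$ in the closed manifold $\Gamma\times X^k$ defines an integral homology class. So the corollary holds with $c=2^g\delta$.
\end{proof}

\end{document}
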